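\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Dp}{\hat{\mathcal{D}}^+}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Aut}{\mathrm{Aut}\,}
\newcommand{\Hom}{\mathrm{Hom}}

\title{Twisted vertex operators and a moonshine module for $E_8(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a holomorphic vertex operator algebra of central charge $128$ whose automorphism group is the finite simple group $E_8(2)$. It has no primary vectors of weight $1$, $2$, $3$ or $5$, and its primary vectors of weight $4$ form the smallest nontrivial representation of $E_8(2)$, of degree $545925250$. The algebra is assembled from the twisted modules of the Barnes--Wall lattice vertex operator algebra for an extraspecial group $2^{1+14}_+$. We construct a triality automorphism and then find the building of $E_8(2)$ inside the weight four subspace. The stabilizer of a point of the building is analyzed by means of the Bernoulli correction terms in the twisted action of a Lie algebra of differential operators on the circle.
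\end{abstract}

\noindent{\em Keywords:} Vertex operator algebras; twisted modules; moonshine; Barnes--Wall lattices; buildings\\
Mathematics Subject Classification 2020: Primary 17B69; Secondary 20D06, 20E42, 11H56

\tableofcontents

\section{Introduction}

\subsection{Twisted vertex operators and moonshine}

The best known application of twisted vertex operators is the construction of the moonshine module $V^\natural$ by Frenkel, Lepowsky and Meurman \cite{FLM}. One adjoins a twisted module to the Leech lattice vertex operator algebra and takes fixed points under an involution. This removes all vectors of weight one. It also creates an automorphism, called triality, which is invisible on the lattice. The resulting group is the Monster, and the primary vectors of weight two carry its smallest nontrivial representation.

It is natural to ask whether this can happen again at a higher weight. Say that a vertex operator algebra has {\em gap} $n$ if $n$ is the least positive weight of a primary vector, so that $V^\natural$ has gap $2$. Holomorphic vertex operator algebras of larger gap are sought in the theory of conformal designs \cite{Ho} and in three-dimensional gravity \cite{W}. Gem\"unden and Keller \cite{GK} found orbifolds of central charges $48$ and $72$ with very few vectors of weight two. To our knowledge, no holomorphic example of gap greater than $2$ has been published.

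Finite groups of Lie type in characteristic two have also appeared in this setting. Griess \cite{G1} found that $V^+_{\sqrt2E_8}$ has automorphism group $O^+_{10}(2)$. Shimakura \cite{Sh} proved that the $\Z_2$--orbifold of the Barnes--Wall lattice vertex operator algebra of rank $32$ has automorphism group $2^{27}.E_6(2)$. This is the closest earlier result that we know.

\subsection{The number $545925250$}

The following count motivates our construction. The Barnes--Wall lattice $L$ of rank $128$ is even and unimodular, with minimal norm $8$. It is preserved by an absolutely irreducible extraspecial group $E=2^{1+14}_+$. If we form an orbifold of $V_L$ by $E$, then nothing survives below weight four except descendants of the vacuum. In weight four there are three sources of primary vectors:
\begin{itemize}
\item the Heisenberg algebra, which contributes $2795$;
\item the $E$--orbits of minimal vectors of $L$, which number $4922775$;
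\item the ground states of the modules twisted by the $8255$ classes of noncentral involutions of $E$, at most $2^{16}$ for each class.
\end{itemize}
If all the ground states survive, the total is
\begin{equation}\label{count}
d=2795+4922775+8255\cdot2^{16}=545925250 .
\end{equation}
This is the smallest degree of a nontrivial representation of $E_8(2)$.

\subsection{Bernoulli polynomials and the building of $E_8(2)$}

Doyon, Lepowsky and Milas \cite{DLMi}, following Bloch \cite{Bl}, constructed an action of a Lie algebra $\Dp$ of differential operators on every twisted module for a Heisenberg vertex operator algebra. Its generators come from quadratic vectors invariant under the whole orthogonal group. The first of these after the conformal vector is a vector $J$ of weight four. It survives in every orbifold by lattice symmetries, so such an orbifold cannot have gap greater than $4$.

In our orbifold, $J$ is moved by a triality automorphism, and its conjugates turn out to be the points of the building of $E_8(2)$. To see this we must control the stabilizer of $J$. Here we use the correction terms of \cite{DLMi}: the value $B_4(\frac12)$ of the fourth Bernoulli polynomial allows $\Dp$ to distinguish the three summands in (\ref{count}).

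\subsection{The present work}

Our main result, Theorem \ref{main}, is that {\em there is a holomorphic vertex operator algebra $V$ of central charge $128$ and gap $4$ with $\Aut V\cong E_8(2)$, whose primary vectors of weight four form the irreducible representation of degree $d$.} Its graded dimension is found in Corollary \ref{char}.

In Section 2 we lift $E$ to $V_L$. In Section 3 we show that orbifolds by $E$ exist, and that exactly one of them retains all the ground states (Theorem \ref{exist}). Triality is constructed in Section 4. The idea of obtaining it from a product of copies of $SL_2$ is that of \cite{FLM}; here the sign computations are replaced by an argument with a group of order $127\cdot7$. In Section 5 we study $J$ and its conjugates, and in Section 6 we identify the group by Tits' local characterization of buildings. The classification of finite simple groups is used only in the last step, to exclude automorphisms outside $E_8(2)$.

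Throughout, a holomorphic vertex operator algebra is simple, rational, $C_2$--cofinite, self-dual and of CFT type, with only one irreducible module. The norm of a lattice vector $\lambda$ is $(\lambda,\lambda)$.

\section{The Barnes--Wall lattice and its untwisted construction}

\subsection{The lattice}

Let $T=\F_2^7$, and let $\R_k\subset\F_2^T$ be the Reed--Muller code of polynomial functions of degree at most $k$. We identify a function with its support. The code $\R_k$ is spanned by the affine subspaces of dimension $7-k$, and $\R_k^\perp=\R_{6-k}$.

Let $\h$ be a complex vector space with an orthogonal basis $\beta_x$ $(x\in T)$ of vectors of norm $8$. Let $E$ be the group generated by the translations $\beta_x\mapsto\beta_{x+t}$ and the sign changes $\beta_x\mapsto(-1)^{c(x)}\beta_x$, $c\in\R_1$. Then $E\cong2^{1+14}_+$ and $\bar E=E/\{\pm1\}=T\oplus T^*$. The relations
\[
g^2=(-1)^{Q(\bar g)},\qquad gh=(-1)^{b(\bar g,\bar h)}hg
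\]
define a quadratic form $Q$ on $\bar E$ with polar form $b$. It has $8255$ nonzero singular vectors. A noncentral element $g$ has trace zero and conjugacy class $\{\pm g\}$. Put $\Omega=\Omega^+_{14}(2)$, acting on $\bar E$.

The Barnes--Wall lattice $L$ is spanned by the vectors $2^{-k}\sum_{x\in C}\beta_x$, where $C$ is an affine subspace of dimension $2k$ and $0\le k\le3$. We recall its standard properties \cite{BW,NRS,G2}.

\begin{itemize}
\item[(L1)] $L$ is even and unimodular, and is spanned by its minimal vectors, which have norm $8$. The group $E$ is normal in $O(L)$, with quotient $\Omega$.
\item[(L2)] Each $E$--orbit $\Phi$ of minimal vectors consists of $128$ mutually orthogonal pairs $\pm\beta$. We call it a {\em frame}. Put $A_\Phi=\{\bar g\mid g\beta=\pm\beta\}$ for $\beta\in\Phi$. Then $\Phi\mapsto A_\Phi$ is a bijection onto one of the two families of maximal totally singular subspaces of $\bar E$, so there are $4922775$ frames. If $\dim(A_\Phi\cap A_{\Phi'})=7-m$, then a vector of $\Phi'$ has $2^m$ nonzero coordinates in the frame $\Phi$, all of the same absolute value.
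\item[(L3)] The lattice $L'=(1-g)L\cong\sqrt2L$ is the same for all $g\in E$ of order $4$. For all $g\in E$ we have $(1-g)L\subset L'$ and $(1-g)L'\subset2L$.
\end{itemize}

The frame $\Phi_0=\{\pm\beta_x\}$ has $A_{\Phi_0}=T^*$. Put $S^+=L/L'$ and $S^-=L'/2L$. These spaces have dimension $64$, and they are dual under the inner product modulo $2$. For $g\in E$ put $N_g=L\cap(1-g)\h$. Write $\Omega_v$ for the stabilizer of $v\in\bar E$.

\begin{lemma}\label{spin}
For $v=\bar g$, the map $1-g$ induces maps $S^+\to S^-$ and $S^-\to2L/2L'\cong S^+$, both denoted $v$, which make $S^+\oplus S^-$ the spinor module of $(\bar E,Q)$.

If $v\neq0$, then $N_g\cap L'=(1-g)L$, and $N_g/(1-g)L$ is an irreducible $\Omega_v$--module. It is the $32$--dimensional kernel of $v$ on $S^+$ if $Q(v)=0$, and it is $S^+$ if $Q(v)=1$.
\end{lemma}

\begin{proof}
The identity $1-gh=(1-g)+(1-h)-(1-g)(1-h)$ and (L3) show that the maps depend linearly on $v$. Since $(1-g)^2$ is $2(1-g)$ if $g^2=1$ and $-2g$ if $g^2=-1$, we have $v^2=Q(v)$. The Clifford algebra is the algebra of $128\times128$ matrices over $\F_2$, so we have its spinor module, and $O(L)$ acts on $S^\pm$ by the half-spin representations of $\Omega$.

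We use the following properties of spinors \cite{C}. For nonsingular $v$, the space $S^+$ is the irreducible spin module of $\Omega_v\cong Sp_{12}(2)$. For singular $v\ne0$, the kernel and image of $v$ coincide. They meet each $S^\pm$ in an irreducible half-spin module, of dimension $32$, for $\Omega^+_{12}(2)\subset\Omega_v$.

If $Q(v)=1$, the remaining assertion is (L3). Let $Q(v)=0$, and choose $h\in E$ of order $4$ commuting with $g$. Then $N_g\cap L'=(1-h)N_g$ has index $2^{32}$ in $N_g$. Also $(1-g)N_g=2N_g\subset2L$, so $N_g$ maps onto the kernel of $v$ in $S^+$. Finally, $(1-g)L/2N_g$ maps onto $vS^+$, so $(1-g)L$ has index at most $2^{32}$ in $N_g$. It therefore equals $N_g\cap L'$.
\end{proof}

\subsection{Lifting the extraspecial group}

The subspace $S^-$ of $L/2L$ is maximal totally singular for the form $\frac12(\lambda,\lambda)$. Choose a totally singular complement, identify it with $S^+$, and define
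\[
\epsilon\big((s,\xi),(s',\xi')\big)=(\xi,s')\in\F_2\qquad(s,s'\in S^+,\ \xi,\xi'\in S^-).
\]
Then $\epsilon(\lambda,\lambda)=\frac12(\lambda,\lambda)$ modulo $2$. We construct $V_L=M(1)\otimes\C_\epsilon[L]$ with the cocycle $(-1)^\epsilon$, where $M(1)$ is the Heisenberg vertex operator algebra of $\h$ \cite{FLM}.

Every $k\in O(L)$ preserves $S^-$. It follows that $\epsilon(k\lambda,k\lambda')-\epsilon(\lambda,\lambda')$ is an alternating form on $S^+$. For each quadratic form $\mu$ on $S^+$ with this polar form, we have an automorphism
\begin{equation}\label{lift}
u\otimes e^\lambda\mapsto(-1)^{\mu(\lambda)}\,ku\otimes e^{k\lambda}
\end{equation}
of $V_L$. These automorphisms form a group $\hat O$, an extension of $O(L)$ by $\Hom(S^+,\pm1)$. For $k=g\in E$ and $v=\bar g$, the alternating form is $(vs,s')$.

\begin{propo}\label{lifting}
For $v\in\bar E$ there is a unique quadratic form $\mu_v$ on $S^+$ with polar form $(vs,s')$ that vanishes on all minimal vectors. Using $\mu_{\bar g}$ in (\ref{lift}) gives an embedding of $E$ as a normal subgroup of $\hat O$. An element $g\in E$ then fixes $e^\lambda$ whenever $g\lambda=\lambda$, and $ge^\beta=e^{g\beta}$ for every minimal vector $\beta$.
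\end{propo}

\begin{proof}
Uniqueness holds because the minimal vectors span $L$. If $g$ is an involution, put
\[
\mu_{\bar g}(\lambda)=\tfrac14(\lambda-g\lambda,\lambda-g\lambda)\bmod2 .
\]
By (L3) this is a quadratic form on $S^+$, and it has the required polar form. For a minimal vector $\beta$, the norm of $\beta-g\beta$ is $0$, $16$ or $32$, so $\mu_{\bar g}(\beta)=0$. Singular vectors span $\bar E$, so sums of these forms give all the $\mu_v$.

By uniqueness, $\mu_v$ is linear in $v$, and $\mu_{kv}=\mu_v\circ k^{-1}$ for $k\in O(L)$. As $E$ acts trivially on $S^+$, the first property shows that the lifts form a copy of $E$, and the second shows that it is normal in $\hat O$. The last statement follows from the formula for $\mu_{\bar g}$, since elements of order $4$ fix no nonzero vector.
\end{proof}

From now on $E$ acts on $V_L$ in this way. The vectors
\[
e_\Phi=\sum_{\beta\in\Phi}e^\beta
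\]
are $E$--invariant primary vectors of weight four.

\section{Twisted modules and orbifolds}

\subsection{Orbifolds of holomorphic vertex operator algebras}

Let $Y$ be holomorphic and let $H$ be a finite $2$--group of automorphisms of $Y$. Each $g\in H$ has a unique irreducible twisted module $Y(g)$ \cite{DLM}. The algebra $Y^H$ is rational and $C_2$--cofinite \cite{Mi,CM}. (This is now known for all finite groups \cite{Ri}.) Its module category is the twisted double of $H$ for a class $\alpha\in H^3(H,\C^\times)$, the {\em anomaly} \cite{Ki,Mc,DNR}. Holomorphic extensions of $Y^H$ correspond to Lagrangian algebras in this category \cite{HKL}, and these are classified in \cite{DS,EG}. We record the consequences that we need.

\begin{itemize}
\item[(O1)] The anomaly vanishes on a subgroup $\langle g\rangle$ of order $2$ if and only if the weights of $Y(g)$ lie in $\frac12\Z$. If $H$ is elementary abelian and $\alpha$ vanishes on all subgroups of order $2$, then $\alpha=0$.
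\item[(O2)] A Lagrangian algebra is given by a subgroup $H_0\subset H$ and a trivialization of $\alpha$ on $H_0$. It involves only the modules $Y(g)$ with $g$ conjugate into $H_0$, and its untwisted part is $Y^{H_0}$. We call it an {\em orbifold of $Y$ by $H$} if $H_0=H$. When $\alpha=0$, the isomorphism classes of orbifolds form a torsor for $H^2(H,\C^\times)$. They are holomorphic vertex operator algebras if the modules $Y(g)$, $g\neq1$, have positive weights.
\item[(O3)] An orbifold determines linear actions $\varphi_g$ of the centralizers $C_H(g)$ on the modules $Y(g)$. These are compatible with the action on $Y$ and with conjugation in $H$, and $\varphi_g(g)=e^{\pm2\pi iL(0)}$. The orbifold is the sum, over conjugacy classes, of the inequivalent irreducible $Y^H$--modules $Y(g)^{C_H(g)}$, and its product respects the multiplication of conjugacy classes. Changing the orbifold by a cocycle $\psi$ multiplies $\varphi_g(h)$ by $\psi(g,h)/\psi(h,g)$.
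\item[(O4)] The normalizer of $H$ in $\Aut Y$ acts on the torsor, compatibly with its action on $H^2(H,\C^\times)$. An element fixes the class of an orbifold if and only if its restriction to $Y^H$ extends to an automorphism of that orbifold.
\end{itemize}

The second assertion of (O1) holds because the standard generators of $H^3(\F_2^n,\C^\times)$ restrict on cyclic subgroups to the linearly independent functions $x_i$, $x_ix_j$ and $x_ix_jx_k$.

\subsection{The twisted modules of $V_L$}

Let $g\in E$ have order $p>1$. By \cite{L,DL2,BK}, there is an isomorphism of graded spaces
\[
V_L(g)\cong S[g]\otimes\C[\pi L]\otimes\cT_g .
\]
Here $S[g]$ is the twisted Heisenberg module, $\pi$ is the projection onto the fixed space of $g$, and $\cT_g$ is the space of ground states. The weight of $\cT_g$ is $\frac14\sum_k\frac kp(1-\frac kp)\dim\h_{(k)}$, where the $\h_{(k)}$ are the eigenspaces of $g$. This equals $4$ for a noncentral involution, $6$ for an element of order $4$, and $8$ for $-1$. For a noncentral involution, $\pi L\subset\frac12L'$ has integral norms and minimal norm at least $4$. In particular, the weights of $V_L(g)$ lie in $\frac12\Z$ for every involution $g$.

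For $\lambda\in N_g$, let $a_\lambda$ be the operator on $\cT_g$ given by the weight-preserving mode of $e^\lambda$. The construction shows that $a_\lambda$ is invertible, that $a_\lambda a_{\lambda'}\in\C^\times a_{\lambda+\lambda'}$, that $a_\lambda$ is a scalar for $\lambda\in(1-g)L$, and that the $a_\lambda$ span $\mathrm{End}\,\cT_g$. Moreover, $(\dim\cT_g)^2=|N_g/(1-g)L|$. Thus $\dim\cT_g=2^{16}$ for a noncentral involution.

\begin{lemma}\label{scalar}
If $g\neq\pm1$, the projective action of $C_E(g)$ on $\cT_g$ is by scalars.
\end{lemma}

\begin{proof}
Let $h\in C_E(g)$ and $\lambda\in N_g$. Then $h\lambda-\lambda\in N_g\cap L'=(1-g)L$, so $h$ conjugates $a_\lambda$ to a multiple $s(h,\lambda)a_\lambda$. The function $s$ is a bicharacter of $C_E(g)\times N_g/(1-g)L$. It is invariant under the centralizer of $g$ in $\hat O$, which maps onto $\Omega_{\bar g}$.

The image of $h\mapsto s(h,\cdot)$ is therefore a submodule, of dimension at most $14$, in an irreducible module of dimension at least $32$ (Lemma \ref{spin}). Hence $s=1$, and $h$ commutes with $\mathrm{End}\,\cT_g$.
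\end{proof}

\begin{propo}\label{anomaly}
The anomaly of $E$ on $V_L$ vanishes.
\end{propo}

\begin{proof}
Let $X=V_L^+\oplus V_L(-1)^+$ be the holomorphic orbifold by $\{\pm1\}$ \cite{DGM,EMS}. The space $\cT_{-1}$ has an orthonormal basis $\delta_t$ $(t\in S^+)$, on which the extraspecial group attached to $L/2L$ acts by
\[
e^{(s,\xi)}\delta_t=(-1)^{(\xi,t)}\delta_{t+s}.
\]
For $v=\bar g$, define $D_v\delta_t=(-1)^{\mu_v(t)}\delta_t$. This operator conjugates $e^{(s,\xi)}$ to $(-1)^{\mu_v(s)}e^{(s,\xi+vs)}$. So $g\otimes D_v$ acts on $V_L(-1)^+$ compatibly with the action of $g$ on $V_L^+$. It preserves the invariant bilinear form, which determines the product of two twisted vectors. Since $\mu_v$ is linear in $v$, we obtain an action of $\bar E$ on $X$.

We claim that the weights of $X(v)$ lie in $\frac12\Z$ for all $v\neq0$. If $v$ is singular, this holds because $X(v)$ is a module for the fixed points in $V_L$ of the four-group $\{\pm1,\pm g\}$, all of whose twisted modules have weights in $\frac12\Z$.

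Let $v$ be nonsingular, and write $v=e+f$ with $e$ and $f$ singular. Then $S^+=\ker e\oplus\ker f$. The form $\mu_e$ vanishes on $\ker e$, since by Lemma \ref{spin} this space is the image of the fixed lattice of an involution over $e$. It induces a nondegenerate form on $S^+/\ker e$, and likewise for $f$. These two forms are equivalent, because $e$ and $f$ are conjugate under $\Omega$. Hence $\mathrm{tr}\,D_v=(\pm2^{16})^2=2^{32}$, and
\[
\mathrm{tr}_X\,v\,q^{L(0)-16/3}=\Big(\frac{\eta(2\tau)}{\eta(4\tau)}\Big)^{64}+2^{32}\Big(\frac{\eta(\tau)\eta(4\tau)}{\eta(2\tau)^2}\Big)^{64}.
\]
By \cite{DLM}, the character of $X(v)$ is proportional to the transform of this function under $\tau\mapsto-1/\tau$, which is
\[
2^{32}q^{2/3}\Big(\prod_{n>0}(1-q^{(2n-1)/4})^{-64}+\prod_{n>0}(1+q^{(2n-1)/4})^{-64}\Big).
\]
The weights thus lie in $6+\frac12\Z$, which proves the claim.

By (O1) there is an orbifold of $X$ by $\bar E$. It is a holomorphic extension of $V_L^E$, and for each $g\in E$ it involves $V_L(g)$ or $V_L(-g)$. Its subgroup $H_0\subset E$ in (O2) therefore maps onto $\bar E$. So $H_0=E$, and the anomaly vanishes.
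\end{proof}

\subsection{The distinguished orbifold}

\begin{lemma}\label{extend}
Let $\phi(v,u)\in\F_2$ be defined for all orthogonal pairs $v,u\in\bar E$. Suppose that $\phi$ is symmetric, that $\phi(v,\cdot)$ is linear on $v^\perp$, and that $\phi(v,v)=0$. Then $\phi$ is the restriction of an alternating bilinear form, which is unique up to adding $b$.
\end{lemma}

\begin{proof}
Choose a symplectic basis $e_i,f_i$, and put $H_i=\langle e_i,f_i\rangle$. After subtracting an alternating form, we may assume that $\phi$ vanishes on $H_i\times H_j$ for $i\ne j$, and that $\phi(e_1+e_i,f_1+f_i)=0$ for $i>1$.

Let $(u_i,v_i)$ and $(u_j,v_j)$ be bases of $H_i$ and $H_j$. The value $\phi(u_i+u_j,v_i+v_j)$ is unchanged if we add $u_i$ to $v_i$ or $v_i$ to $u_i$, and similarly for $j$. So it is a number $\phi_{ij}$ independent of the bases. For distinct $i,j>1$, evaluating $\phi(e_1+e_i+e_j,\cdot)$ on $f_i+f_j=(f_1+f_i)+(f_1+f_j)$ gives $\phi_{ij}=\phi_{1i}+\phi_{1j}=0$.

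For any $u=\sum u_i$, the space $u^\perp$ is spanned by the vectors of $H_i$ orthogonal to $u_i$ and by the vectors $v_i+v_j$ as above. Thus $\phi=0$. Finally, an alternating form vanishing on all orthogonal pairs is a multiple of $b$.
\end{proof}

\begin{theo}\label{exist}
There is a unique orbifold $V$ of $V_L$ by $E$ for which $C_E(g)$ acts trivially on $\cT_g$ for all $g\neq\pm1$. The restriction to $V_L^E$ of every element of $\hat O$ extends to an automorphism of $V$.
\end{theo}

\begin{proof}
Choose any orbifold. By Lemma \ref{scalar}, $C_E(g)$ acts on $\cT_g$ by a character. This character is trivial on $g$, because $\cT_g$ has integral weight. It is also trivial on $-1$, which is a commutator in $C_E(g)$. By compatibility with conjugation, $g$ and $-g$ give the same character. We may therefore write it as $h\mapsto(-1)^{\phi(\bar g,\bar h)}$, where $\phi(v,\cdot)$ is linear on $v^\perp$ and $\phi(v,v)=0$. Put $\phi(0,\cdot)=0$.

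We show that $c(u,v)=\phi(u,v)+\phi(v,u)$ vanishes. By (O3), $c$ does not depend on the chosen orbifold, so it is $\Omega$--invariant. For distinct nonzero orthogonal vectors it therefore depends only on $Q(u)$ and $Q(v)$.

Take a $7$--dimensional subspace on which $b$ vanishes and $Q$ does not. On this subspace the matrix $(\phi(v,u))$ has rank at most $7$, so the matrix $(c(u,v))$ has rank at most $14$. There are $63$ nonzero singular vectors and $64$ nonsingular vectors in the subspace. A matrix of either size with zeros on the diagonal and ones elsewhere has rank at least $62$. Hence $c(u,v)=0$ when $Q(u)=Q(v)$.

Now let $u,v$ span a totally singular plane. For $w\in\langle u,v\rangle^\perp$ we have
\[
\phi(u,w)+\phi(v,w)+\phi(u+v,w)=c(u,w)+c(v,w)+c(u+v,w).
\]
The left side is linear in $w$. The right side vanishes for singular $w$, and such $w$ span $\langle u,v\rangle^\perp$. So both sides vanish identically. Taking $w$ nonsingular gives $c(u,w)=0$ in the remaining case.

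The group $H^2(E,\C^\times)$ is obtained by inflation from $\bar E$, and is the group of alternating forms on $\bar E$ modulo $b$ \cite{BE}. By Lemma \ref{extend} and (O3), exactly one orbifold has $\phi=0$. It is fixed by $\hat O$, and (O4) applies.
\end{proof}

The algebra $V$ is holomorphic of central charge $128$. We write $V[g]=V_L(g)^{C_E(g)}$, and we let $W$ be the space of primary vectors of weight four in $V$.

\begin{propo}\label{low}
We have $V_1=0$, $V_2=\C\omega$, $V_3=\C L(-1)\omega$, and
\begin{equation}\label{three}
V_4=M(1)^E_4\ \oplus\ \bigoplus_\Phi\C e_\Phi\ \oplus\ \bigoplus_{\bar g}\cT_g ,
\end{equation}
where $\bar g$ runs over the nonzero singular vectors. Moreover, $\dim W=d$.
\end{propo}

\begin{proof}
Nonzero lattice vectors and twisted modules first contribute in weight four, as shown in (\ref{three}). Since $E$ is absolutely irreducible and contains $-1$, it has no invariants of odd degree and only one in $\h\otimes\h$. This gives the weights below four. Molien's formula gives
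\[
\dim S^4(\h)^E=2^{-14}\Big(\binom{131}{4}+(2^{14}-1)\binom{65}{2}\Big)=2795,
\]
so $\dim M(1)^E_4=2797$. The vacuum has two Virasoro descendants of weight four, and $W$ is their orthogonal complement. Now use (\ref{count}).
\end{proof}

\section{Triality}

\subsection{A second description of $V$}

Put $\alpha_x=\beta_x/2$. Let $N$ be the lattice spanned by the $\alpha_x$ and the vectors $\frac12\sum_{x\in c}\alpha_x$, $c\in\R_3$. The code $\R_3$ is doubly even and self-dual, with minimal weight $16$. So $N$ is even and unimodular, and its only roots are the $\pm\alpha_x$.

The weight one space of $V_N$ generates the subalgebra $\cA=\bigotimes_{x\in T}V_{\Z\alpha_x}$, and the group $SL_2(\C)^T$ acts on $V_N$. The automorphisms of $V_N$ that are trivial on $\cA$ form the group $Z=\F_2^T/\R_3$.

Put $L_0=L\cap N$. The generators of $L$ with $k\le2$ lie in $N$, and the others have the form $\frac14\sum_{x\in c}\alpha_x$ with $c\in\R_1$. Hence
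\[
D=\Hom(N/L_0,\C^\times)\cong(L+N)/N\cong\R_1,\qquad V_N^D=V_{L_0}.
\]

Identify $T$ with the field $\F_{128}$. Let $F\subset GL(T)$ be the group of order $127\cdot7$ generated by the multiplications and the Frobenius map. It permutes the $\beta_x$ and preserves $L$ and $N$. As $|F|$ is odd, we may lift $F$ to $\hat O$.

Each element of $EF$, restricted to $V_{L_0}$, extends to $V_N$, uniquely up to $D$. Let $\cN\subset\Aut V_N$ be the group of all extensions of elements of $E$. It has order $2^{23}$, and
\[
V_N^{\cN}=V_{L_0}^E\subset V .
\]
We lift $F$ once more, to a subgroup of $\Aut V_N$ normalizing $\cN$.

\begin{lemma}\label{second}
$V$ is an orbifold of $V_N$ by $\cN$, and its class is fixed by $F$.
\end{lemma}

\begin{proof}
By (O2) we must show that $V$ and $V_N$ have no common irreducible $V_{L_0}^E$--submodule other than $V_{L_0}^E$. Two irreducible twisted $V_{L_0}$--modules have a common $V_{L_0}^E$--constituent only if they are conjugate under $E$ \cite{DRX}. The constituents of $V_N$ come from the modules $V_{L_0+\lambda}$ with $\lambda\in N$. Those of $V$, apart from $V_{L_0}^E$, come from $g$--twisted modules with $g\ne1$ or from $V_{L_0+\lambda}$ with $\lambda\in L\setminus L_0$. This proves the first statement. The second follows from Theorem \ref{exist} and (O4).
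\end{proof}

\subsection{Construction of the triality automorphism}

\begin{lemma}\label{cocycle}
Let $\mathcal M=\F_2^T/\R_k$ with $1\le k\le5$. For $m\geq0$, let $\R_1^m\rtimes T$ act on $\mathcal M$ through translations. There are exactly two $F$--equivariant $1$--cocycles $\R_1^m\rtimes T\to\mathcal M$. They are zero and the coboundary of the indicator function of $0\in T$.
\end{lemma}

\begin{proof}
The group $T$ acts trivially on $\R_j/\R_{j-1}=\Lambda^jT^*$. A generator $\zeta$ of $\F_{128}^\times$ has on this space the eigenvalues $\zeta^{-n}$, where $0\le n\le127$ has exactly $j$ binary digits equal to $1$. Thus the $F$--module $T^*$ occurs only for $j=1$, and $T$ occurs only for $j=6$, in both cases once. Also $\mathrm{End}_F\,T=\F_2$.

On $\R_1^m$ an equivariant cocycle is a homomorphism commuting with $T$ and $F$. It kills the linear functions, since $T^*$ does not occur in $\mathcal M$. It then kills the constants, which are differences of translates of linear functions.

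If the cocycle is nonzero on $T$, its leading term for the degree filtration is a nonzero $F$--homomorphism $T\to\Lambda^jT^*$. There is only one of these, so there is at most one nonzero cocycle. The stated coboundary is nonzero because $k\le5$.
\end{proof}

Let $(e^+,\alpha,e^-)$ be a standard basis of $\mathfrak{sl}_2$. Define automorphisms $\bi$ and $\bj$ by $\bi e^\pm=-e^\pm$ and $\bj e^\pm=e^\mp$, and use the same letters for lifts to $SL_2(\C)$. Choose $\sigma_0\in SL_2(\C)$ of order $3$ that permutes $\bi,\bj,\bi\bj$ cyclically up to sign.

Once standard bases $(e^+_x,\alpha_x,e^-_x)$ are chosen in the factors of $\cA$, we write $\bi_c=\prod_{x\in c}\bi_x$ and $\bj_c=\prod_{x\in c}\bj_x$. We then let $T$ permute the factors of $\cA$, and let $\sigma_0$ act diagonally on $V_N$.

\begin{theo}\label{triality}
The standard bases can be chosen so that:
\begin{itemize}
\item[(a)] $e_x^\pm(-3)e_x^\pm(-1)\one=e^{\pm\beta_x}$;
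\item[(b)] $\cN$ acts faithfully on $\cA$ as the group $\{\bi_c\,\bj_{c'}\,t\mid c,c'\in\R_1,\ t\in T\}$;
\item[(c)] $\sigma_0$ normalizes $\cN$, and its restriction to $V_N^{\cN}$ extends to an automorphism $\sigma$ of $V$.
\end{itemize}
\end{theo}

\begin{proof}
Condition (a) determines each pair $e^\pm_x$ up to a common sign. The group $F$ has odd order and preserves the line $\C e_{\Phi_0}$, so it permutes the vectors $e^{\pm\beta_x}$. Again because $|F|$ is odd, we can choose the signs so that $F$ permutes the standard bases.

By Proposition \ref{lifting}, $\cN$ also permutes the vectors $e^{\pm\beta_x}$. So an element of $\cN$ lying over the product of a sign change $c'$ and a translation $t$ acts on $\cA$ as $\bi_f\,\bj_{c'}\,t$, for some $f\in\F_2^T$. The group $D$ acts as $\{\bi_c\mid c\in\R_1\}$. Thus $f$ defines an $F$--equivariant cocycle
\[
E=\R_1\rtimes T\to\F_2^T/\R_1 .
\]
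By Lemma \ref{cocycle} this cocycle is zero, possibly after changing the sign of $e_0^\pm$. The group in (b) has order $2^{23}$, so (b) follows.

Now $\sigma_0$ commutes with $F$ and normalizes the group in (b). It therefore normalizes $Z\cN$ and permutes the $F$--stable complements of $Z$ in $Z\cN$. These complements correspond to the $F$--equivariant cocycles $\cN\cong\R_1^2\rtimes T\to Z$, of which there are two. Since $\sigma_0$ has order $3$, it normalizes $\cN$.

By the same reasoning, together with Lemma \ref{second} and (O4), it remains to show that $H^2(\cN,\C^\times)^F$ has order at most $2$. Put $\cN_0=\R_1^2$, with character group $\hat\cN_0=(\F_2^T/\R_5)^2$. The Hochschild--Serre spectral sequence filters $H^2(\cN,\C^\times)$ by subquotients of
\[
\Lambda^2T^*,\qquad H^1(T,\hat\cN_0),\qquad\Lambda^2\hat\cN_0 .
\]
Taking $F$--invariants is exact on these $2$--groups.

Since $2^a+2^{a'}$ is never divisible by $127$, neither $T\otimes T$ nor $T^*\otimes T^*$ has nonzero invariants. So the first term contributes nothing. The $F$--module $\hat\cN_0$ is the sum of two copies of $T$ and two trivial modules, so the third term has a one-dimensional space of invariants. In the second term, an invariant class is represented by an equivariant cocycle, which is a coboundary by Lemma \ref{cocycle}. This proves (c).
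\end{proof}

\section{The Lie algebra $\Dp$ and the weight four subspace}

\subsection{The vector $J$ and its stabilizer}

For a nondegenerate subspace $\mathfrak c$ of a weight one space, with orthonormal basis $h_1,\dots,h_n$, put
\[
J(\mathfrak c)=\sum_k h_k(-2)h_k(-2)\one .
\]
Let $J=J(\h)\in V_4$. Write $M(1)^O$ for the invariants of the orthogonal group of $\h$. Up to weight four, $M(1)^O$ is spanned by $J$ and the Virasoro descendants of $\one$.

In $V_{\Z\alpha}$, put $e^{\pm2\alpha}=e^\pm(-3)e^\pm(-1)\one$. Then $e^\pm(-2)^2\one=-2e^{\pm2\alpha}$, and hence
\begin{equation}\label{sl2}
J\big(\C(e^+\pm e^-)\big)=y(\alpha)\mp(e^{2\alpha}+e^{-2\alpha}).
\end{equation}
Here $y(\alpha)=\frac12(e^+(-2)e^-(-2)+e^-(-2)e^+(-2))\one$ is an even polynomial in the $\alpha(-n)$, independent of the scaling of $e^\pm$. For each frame define
\[
y_\Phi=\sum_{\pm\beta\in\Phi}y(\beta/2),\qquad J^\pm_\Phi=y_\Phi\pm e_\Phi\ \in V_4 ,
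\]
where the sum has one term for each pair $\pm\beta$.

Let $G=\Aut V$, and let $P$ be the stabilizer of $J$ in $G$.

\begin{propo}\label{stab}
There is a surjective homomorphism $P\to\Omega$ such that, for the resulting action on frames,
\[
k\,e_\Phi=\pm e_{k\Phi},\qquad k\,y_\Phi=y_{k\Phi}\qquad(k\in P).
\]
Its kernel contains an element that interchanges $J^+_{\Phi_0}$ and $J^-_{\Phi_0}$.
\end{propo}

\begin{proof}
Consider the generator $L^{(1)}_0$ of $\Dp$. By \cite[Section 7]{DLMi}, it acts on twisted and untwisted modules as the zero mode of one fixed vector of $M(1)^O$, whose components have weight at most four. It therefore commutes with $P$. On a module twisted by $g$ of order $p$ it is given by
\[
-\sum_{k=1}^{128}\sum_{n>0}n^2h_k(-n)h_k(n)+\frac18\sum_{r=0}^{p-1}\dim\h_{(r)}\,\big(B_4(r/p)-B_4(0)\big),
\]
where the $h_k$ form an orthonormal basis of $\h$. Its eigenvalues on the first summand of (\ref{three}) are negative. It is zero on the second summand. On the third it equals $8(B_4(\frac12)-B_4(0))=\frac12$. So $P$ preserves each of the three summands.

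Put $s_\Phi=(e_\Phi)_3e_\Phi$. This is the coefficient of $z^4$ in $\sum_{\beta\in\Phi}\exp(\sum_{n>0}\beta(-n)z^n/n)\one$. Terms of odd degree in $\beta$ cancel, and the quadratic terms are orthogonally invariant. Thus
\[
s_\Phi=\tfrac1{24}\sum_{\beta\in\Phi}\beta(-1)^4\one+s_0,
\]
with $s_0\in M(1)^O_4$ independent of $\Phi$. In the same way, $y_\Phi=\kappa s_\Phi+y_0$, with $\kappa\in\C$ and $y_0\in M(1)^O_4$ independent of $\Phi$.

The zero modes of $M(1)^E_4$ are diagonal in the basis $e_\Phi$. Let $\dim(A_\Phi\cap A_{\Phi'})=7-m$ and $\beta'\in\Phi'$. By (L2), the eigenvalue of the zero mode of $s_\Phi$ on $e_{\Phi'}$ is a fixed constant plus
\[
\tfrac1{24}\sum_{\beta\in\Phi}(\beta,\beta')^4=\tfrac1{24}\,2^{13-m}.
\]
So the lines $\C e_\Phi$ are the joint eigenspaces, and $P$ permutes them. Invariance of the bilinear form gives $ke_\Phi=\pm e_{k\Phi}$. Hence $ks_\Phi=s_{k\Phi}$ and $ky_\Phi=y_{k\Phi}$, and the permutation of frames preserves $m$.

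By Chow's theorem on half dual polar graphs \cite[Section 9.4]{BCN}, such a permutation is induced by a unique element of $\Omega$. Surjectivity follows from Theorem \ref{exist}. For the last statement, use a character of $S^+$ that is nontrivial on $\beta_0$; note that $\beta_0\notin L'$.
\end{proof}

\subsection{Lines and planes}

By (\ref{sl2}) and Theorem \ref{triality}, $\sigma$ permutes cyclically the three vectors of the set
\[
\ell=\{J,\ J^+_{\Phi_0},\ J^-_{\Phi_0}\}.
\]

Let $U\subset T$ be a subspace of dimension two. Consider the vectors $\frac12\sum_{x\in C}\pm\beta_x$, where $C$ is a coset of $U$. They form two frames $\Phi_U$ and $\Phi'_U$, according as the number of minus signs is even or odd. These are the two frames $\Phi$ with $A_\Phi\cap T^*=U^\perp$. Put
\[
\Pi_U=\{J,\ J^\pm_{\Phi_0},\ J^\pm_{\Phi_U},\ J^\pm_{\Phi'_U}\}.
\]

\begin{propo}\label{plane}
The set $\Pi_U$ has the structure of a projective plane over $\F_2$ in which the lines through $J$ are the three sets $\{J,J^+_\Phi,J^-_\Phi\}$. This plane is preserved by $\sigma$, and by every element of $P$ that preserves the set $\Pi_U$.
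\end{propo}

\begin{proof}
For a coset $C$ of $U$, embed $\cA_C=\bigotimes_{x\in C}V_{\Z\alpha_x}$ in $V_{D_4}$, where $D_4$ is spanned by the $\alpha_x$ $(x\in C)$ and half their sum. Then
\[
(V_{D_4})_1=\mathfrak{sl}_2^{\,C}\oplus(\C^2)^{\otimes C}.
\]
Let $z$ be the involution of $V_{D_4}$ with fixed algebra $\cA_C$. The group $\langle z,\bi_C,\bj_C\rangle$ is elementary abelian of order $8$. Its eigenspaces $\mathfrak c_{C,\chi}$ on $(V_{D_4})_1$ are indexed by its seven nontrivial characters $\chi$, and each has dimension four. (They form the orthogonal decomposition of $\mathfrak{so}_8$ described in \cite{KT}.) Each $J(\mathfrak c_{C,\chi})$ is fixed by $z$, so it lies in $\cA_C$. Identify the character groups for the different cosets by means of the three generators, and put
\[
J_\chi=\sum_CJ(\mathfrak c_{C,\chi})\in\cA .
\]

The vector $J(\mathfrak c_{C,\chi})$ depends only on the standard bases in the factors of $\cA_C$, and not on their order. So $T$ fixes $J_\chi$. For $c\in\R_1$ the set $c\cap C$ has even size, so $\bi_c$ and $\bj_c$ commute with $z$, $\bi_C$ and $\bj_C$, and they also fix $J_\chi$. By Theorem \ref{triality}(b), $J_\chi\in V_N^{\cN}\subset V$.

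The three characters with $\chi(z)=1$ give the vectors of $\ell$. Suppose that $\chi(z)=-1$. The eigenvalue of $\bi_C$ on a root vector for $\frac12\sum\pm\alpha_x$ records the parity of the number of minus signs. So $\chi(\bi_C)$ selects a frame $\Phi\in\{\Phi_U,\Phi'_U\}$. The involution $\bj_C$ acts as $-1$ on the Cartan subalgebra. Hence $\mathfrak c_{C,\chi}$ has an orthogonal basis of vectors $e^+\pm e^-$ attached to the roots $\pm\beta/2$, for $\beta\in\Phi$ supported on $C$, where the sign is $\chi(\bj_C)$.

By (\ref{sl2}), $J_\chi=y_\Phi+\sum_{\beta\in\Phi}r_\beta e^\beta$ with $r_\beta r_{-\beta}=1$. Invariance under $E$ makes all the $r_\beta$ equal, so $J_\chi=J^\pm_\Phi$. The two values of $\chi(\bj_C)$ give the two signs.

We have thus identified $\Pi_U$ with the set of nontrivial characters of a group of order $8$. This is a projective plane, with the stated lines through $J$. It is preserved by $\sigma$, because $\sigma_0$ normalizes $\langle z,\bi_C,\bj_C\rangle$ and acts on it in the same way for every $C$.

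Each of the four lines not containing $J$ picks one sign for each of the three frames. Two such lines meet in one point, so these lines are exactly the choices of signs with a certain fixed product.

Now consider the invariant trilinear form $(u,u'_3u'')$, which is symmetric on $W$. Its value on $e_{\Phi_0},e_{\Phi_U},e_{\Phi'_U}$ is a sum of signs, one for each triple of vectors from the three frames with sum zero. The group $E$ is transitive on these triples: it is transitive on $\Phi_0$, and the stabilizer of $\beta_x$ is transitive on the four vectors of $\Phi_U$ having inner product $-4$ with $\beta_x$. So all the signs agree, and the value is nonzero. An element of $P$ preserving $\Pi_U$ therefore permutes $e_{\Phi_0},e_{\Phi_U},e_{\Phi'_U}$ with signs whose product is $1$. It follows that it preserves the four remaining lines.
\end{proof}

\subsection{Generation by the weight four subspace}

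\begin{propo}\label{generate}
$V$ is generated by $\omega$ and $W$.
\end{propo}

\begin{proof}
We use the Galois correspondence of Dong and Mason \cite{DM}. If a compact Lie group acts faithfully and continuously on a simple vertex operator algebra, then every orthogonally complemented subalgebra containing the fixed points is the fixed algebra of a closed subgroup. The algebras $M(1)$ and $V_L$ are unitary. The two generating subspaces used below are stable under $L(0)$, $L(1)$ and the antilinear involution, so the subalgebras that they generate are orthogonally complemented.

The algebra $M(1)^O$ is generated by $\omega$ and $J$ \cite{Li}. So the vectors of weight at most four in $M(1)^E$ generate $M(1)^H$, where $H$ is their pointwise stabilizer in the real orthogonal group. This group fixes each quartic form $\sum_{\beta\in\Phi}(\beta,\cdot)^4$. The maxima of this form on the sphere of norm $8$ are the vectors of $\Phi$. So $H$ preserves every frame, and $H=E$ by (L1) and (L2).

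Next, $M(1)^E$ is the fixed algebra in $V_L$ of the compact group generated by $E$ and the torus $\Hom(L,U(1))$. The pointwise stabilizer of the vectors $e_\Phi$ in this group is $E$, since the minimal vectors span $L$. Hence $V_L^E$ is generated by its vectors of weight at most four.

The subalgebra generated by $\omega$ and $W$ is therefore a sum of some of the inequivalent irreducible $V_L^E$--modules $V[g]$. It contains $V[g]$ for every noncentral involution $g$. In a simple vertex operator algebra, $Y(u,x)u'\neq0$ for all nonzero $u,u'$ \cite[Proposition 11.9]{DL1}. If $gh\neq\pm1$, the product of $V[g]$ and $V[h]$ is thus a nonzero submodule of $V[gh]$. So the subalgebra contains $V[g]$ for all $g\ne\pm1$.

For such $g$, the product of $V[-1]$ and $V[g]$ is nonzero and lies in $V[g]$. By invariance of the bilinear form, the product of $V[g]$ with itself has a nonzero component in $V[-1]$. So the subalgebra contains $V[-1]$ as well.
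\end{proof}

\section{Main results}

\subsection{A chamber system of type $E_8$}

Fix a complete flag $U_1\subset\dots\subset U_7=T$, and put $Z_k=U_{7-k}^\perp\subset T^*$ for $0\le k\le6$. Let $A=T^*$, and let $A'$ be the other maximal totally singular subspace of $\bar E$ containing $Z_6$. The subspaces
\[
A',\ A,\ Z_5,\ Z_4,\ Z_3,\ Z_2,\ Z_1
\]
form a chamber of the building of $\Omega$. We give them the types $2,3,4,5,6,7,8$, in this order. In the diagram of type $D_7$, the nodes $2$ and $3$ are joined to $4$, and $4,5,6,7,8$ form a path.

Let $B\subset P$ be the stabilizer of this chamber. For $2\le j\le8$, let $P_j\subset P$ be the stabilizer of all its members except the one of type $j$. Finally, put
\[
P_1=\langle B,\sigma\rangle,\qquad\Gamma=\langle P,\sigma\rangle=\langle P_1,\dots,P_8\rangle .
\]

\begin{propo}\label{chamber}
We have $|P_j:B|=3$ for all $j$. The chamber system $\Gamma/B$, with $j$--adjacency defined by $P_j$, has type $E_8$. Its diagram is obtained from the one above by joining the node $1$ to the node $3$.
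\end{propo}

\begin{proof}
The residues of types not involving $1$ are those of the building of $\Omega$.

Let $R\subset P$ be the stabilizer of $A$. By Proposition \ref{stab}, $R$ is the stabilizer of $\ell$ in $P$, and it permutes the sets $\Pi_U$ through its quotient $GL(T)$. The element $\sigma$ preserves $\ell$ and every $\Pi_U$. So the actions on $\ell$ and on the set of planes $\Pi_U$ give a surjective homomorphism
\[
\langle R,\sigma\rangle\to S_3\times GL(T).
\]
The stabilizer of $J$ in $\langle R,\sigma\rangle$ lies in $P$ and preserves $\ell$, so it is $R$.

Let $B_T$ be the stabilizer of our flag in $GL(T)$. Then $B$ is the full preimage of $S_2\times B_T$, and $P_1$ is the full preimage of $S_3\times B_T$. For $j\neq1,3$, the group $P_j$ is the preimage of the product of $S_2$ with a minimal parabolic subgroup of $GL(T)$. Hence $|P_1:B|=3$, and the residues of type $\{1,j\}$ with $j\ne3$ are generalized digons.

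It remains to treat $H=\langle P_1,P_3\rangle$. For $2\le k\le7$ put
\[
\Sigma_k=\bigcup_{U_1\subset U\subset U_k}\Pi_U
=\{J\}\cup\{J^\pm_\Phi\mid\dim(A_\Phi\cap A')=6,\ A_\Phi\supset Z_{7-k}\}.
\]
To check the equality, note that $\dim(A_\Phi\cap A')$ is always even. For $\Phi\neq\Phi_0$, it therefore equals $6$ exactly when $A_\Phi\cap A$ is a hyperplane $U^\perp$ of $Z_6$.

The first description shows that $\sigma$ preserves $\Sigma_k$, and the second shows that $P_3$ does. So $H$ preserves every $\Sigma_k$. By Proposition \ref{plane}, it acts by collineations on the plane $\Sigma_2=\Pi_{U_2}$.

An element of $H$ that fixes $J$ and preserves $\ell$ lies in $R$. The sets $\Sigma_k$ determine the flag $U_1\subset\dots\subset U_7$, so such an element lies in $B$. Furthermore, $P_1$ preserves $\ell$ and is transitive on its points, while $P_3$ fixes $J$ and is transitive on the lines through $J$. Thus $H/B$ is the chamber system of flags of the plane $\Sigma_2$, as required.
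\end{proof}

\subsection{The automorphism group and the graded dimension}

We use the following facts about $E_8(2)$ \cite{At,Lu}. It is simple, its Schur multiplier and outer automorphism group are trivial, and the smallest degree of a nontrivial complex representation is $d$.

\begin{theo}\label{main}
The orbifold $V$ of Theorem \ref{exist} is a holomorphic vertex operator algebra of central charge $128$ with the following properties.
\begin{itemize}
\item[(a)] $V$ has no primary vectors of weight $1$, $2$ or $3$. The space $W$ of primary vectors of weight $4$ has dimension $545925250$, and together with $\omega$ it generates $V$.
\item[(b)] The group $\Gamma$ is isomorphic to $E_8(2)$, and acts irreducibly on $W$.
\item[(c)] $\Aut V=\Gamma$.
\end{itemize}
\end{theo}

\begin{proof}
Part (a) is Propositions \ref{low} and \ref{generate}.

(b) Let $K$ be the kernel of the action of $\Gamma$ on $\Gamma/B$. The diagram $E_8$ has no subdiagram of type $C_3$ or $H_3$. By Tits' theorem \cite{T2} (see also \cite[Chapter 4]{Ro}), the universal $2$--cover of $\Gamma/B$ is therefore a building of type $E_8$. Each panel has three chambers, so it is the building of $E_8(2)$ \cite{T1}.

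The lifts of the elements of $\Gamma/K$ form a chamber-transitive group of type-preserving automorphisms of this building. By Seitz's theorem \cite{Se}, this group is $E_8(2)$. As $E_8(2)$ is simple, its nontrivial quotient $\Gamma/K$ is isomorphic to $E_8(2)$.

Let $W'$ be the span of the projections to $W$ of the $\Gamma$--conjugates of $J$. The normal subgroup $K$ fixes $J$, so it acts trivially on $W'$. Since $\sigma J\neq J$, the action of $\Gamma/K$ on $W'$ is nontrivial. Hence $\dim W'\geq d=\dim W$. It follows that $W'=W$ and that $W$ is irreducible. By (a), $K=1$.

(c) The group $G=\Aut V$ is a linear algebraic group \cite{DG}, and it acts faithfully on $W$. It contains no nontrivial scalar, because it preserves nonzero bilinear and trilinear forms. The stabilizer $P$ of $J$ lies in $\Gamma$ and so is finite. Hence $\dim G\le d$.

The group $\Gamma$ has no nontrivial projective representation of degree less than $d$. It also has no proper subgroup of index at most $d+1$. For index at most $d$, this follows from the bound on degrees. The number $d+1$ is odd, and subgroups of odd index are parabolic, of much larger index.

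Thus $W$ is primitive and tensor indecomposable for $\Gamma$. By Clifford's theorem, every nontrivial closed normal subgroup of $G$ is irreducible on $W$. A minimal one is then a direct product of fewer than $d$ nonabelian simple groups. Each factor is normalized by $\Gamma$, so there is only one factor, say $S$. Since $S$ has trivial centralizer and solvable outer automorphism group, we have $\Gamma\subset S\subset G\subset\Aut S$.

Suppose that $S$ is infinite. It has no nontrivial projective representation of degree less than $d$, so it is a classical group of dimension at least $d(d-1)/2$. This is impossible.

So $S$ is finite, and we apply the classification of finite simple groups and the degree bounds of \cite{LS}.
\begin{itemize}
\item The sporadic groups are smaller than $\Gamma$.
\item An alternating group containing $\Gamma$ has degree greater than $d+1$, and so has no faithful representation of degree $d$.
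\item Every nontrivial projective representation of $\Gamma$ in odd characteristic has degree greater than $2^{27}$, and in characteristic two it has degree at least $248$. So if $S$ is of Lie type, it is either $E_8(2^n)$ or a classical group whose natural module has dimension at least $248$. By \cite{LS}, of these only $E_8(2)$ has a faithful complex representation of degree $d$.
\end{itemize}
Hence $S=\Gamma$, and $G=\Gamma$.
\end{proof}

\begin{corol}\label{char}
$V$ has no primary vectors of weight $5$. Its graded dimension is the unique function of the form $j^{1/3}f(j)$, with $f$ a polynomial of degree five, that begins
\[
q^{-16/3}\big(1+q^2+q^3+545925252\,q^4+545925252\,q^5+\cdots\big).
\]
\end{corol}

\begin{proof}
We compare weights four and five in each summand of (\ref{three}).
\begin{itemize}
\item We have $\dim(\h\otimes S^3\h)^E=\binom{130}{3}/128=2795$, so $\dim M(1)_5^E=2797$.
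\item The stabilizer in $E$ of a minimal vector fixes only one line in $\h$, so each frame contributes one vector of weight five.
\item For a noncentral involution $g$, the weight five space of $V_L(g)$ is $(\h_{(0)}\oplus S^2\h_{(1)})\otimes\cT_g$. Its $C_E(g)$--invariants have dimension $\dim\cT_g$.
\end{itemize}
In each case the injective map $L(-1)$ is therefore bijective. So the primary vectors of weight five form the part of $V_L^E$ spanned by $e^\lambda$ with $\lambda$ of norm $10$.

A nontrivial character of $\bar E$ defines an automorphism of $V$, acting on each $V[g]$ by its value at $\bar g$. This automorphism fixes those primary vectors. Since $\Gamma$ is simple, all of $\Gamma$ fixes them. But $\Hom(S^+,\pm1)$ has no nonzero fixed vector in this space, because $L'$ has minimal norm $16$. So the space is zero.

By Zhu's theorem \cite{Z}, the graded dimension has the form $j^{1/3}f(j)$ with $f$ of degree five. Such a function is determined by its first six coefficients.
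\end{proof}

\begin{remark}
The next coefficient is $\dim V_6=76322319758924$. After subtracting the $4+2d$ Virasoro descendants, we find $76321227908420$ primary vectors of weight six. This number is again the degree of an irreducible character of $E_8(2)$, namely the unipotent character $\phi_{35,2}$. We have not proved that these vectors afford that character.
\end{remark}

\end{document}
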